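\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,geometry,parskip,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ten}{\otimes}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\vphi}{\varphi}
\newcommand{\rec}{\rightsquigarrow}
\newcommand{\St}{\mathrm{St}}
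\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\gc}[2]{[\![#1,#2]\!]}
\providecommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{titlepage}
\begin{center}
\vspace*{2cm}
{\LARGE\bfseries Cocycle flow and bulk reconstruction\\[4pt] beyond hyperfiniteness}

\vspace{2cm}
\textbf{Abstract}
\end{center}

Crann and Kang characterized complementary recovery in holographic codes by the intertwining of bulk and boundary Connes cocycles, and proved an approximate version for hyperfinite bulk algebras. We show that, for every bulk algebra, (approximate) intertwining at one nonzero time, in one of the two complementary regions, is equivalent to (approximate) reconstruction of all operators in both regions. We then ask when the reconstruction can always be performed by quantum channels. Among bulk algebras with Kirchberg's QWEP property, this happens exactly for the hyperfinite ones. Among all bulk algebras that characterization is false: we construct a non-hyperfinite type $\mathrm{II}_1$ factor for which cocycle intertwining always yields recovery channels. It comes from an infinite simple group whose approximate representations, in arbitrary tracial von Neumann algebras, are close to exact ones after a small change of corner.

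\vfill
\end{titlepage}

\tableofcontents
\newpage

\section{Introduction}

In the error correction picture of the AdS/CFT correspondence \cite{ADH,Harlow}, an isometry encodes the bulk Hilbert space in the boundary Hilbert space. Subregion duality becomes complementary recovery: a bulk algebra $\B$ is recovered from a boundary algebra $\A$, and $\B'$ from $\A'$. Kang and Kolchmeyer \cite{KK} characterized this property by relative entropies for general von Neumann algebras. Guided by the kink transform of \cite{Bousso}, Crann and Kang \cite[Theorem 1.1]{CK} showed that it holds exactly when the encoding intertwines the Connes cocycles of both $\B$ and $\B'$ at all times.

In a large $N$ limit one has a sequence of encodings, and recovery is only asymptotic \cite{FL}. Let $\B$ be a von Neumann algebra on $\cH$ with a cyclic and separating unit vector $\Om$. By a \emph{code over $\B$} we mean isometries $V_n:\cH\to\K_n$ and von Neumann algebras $\A_n$ on $\K_n$ for which $V_n\Om$ is cyclic and separating. As in \cite{CK}, these Hilbert spaces are separable. The code has \emph{channel recovery} if there are channels (normal unital completely positive maps) $R_n:\B\to\A_n$ and $R_n':\B'\to\A_n'$ with
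$$V_n^*R_n(b)V_n\to b,\qquad V_n^*R_n'(b')V_n\to b'\qquad\text{weakly, for all } b\in\B,\ b'\in\B'.$$
By \cite[Theorem 1.2]{CK}, channel recovery implies asymptotic intertwining of cocycles, which implies asymptotic privacy. The converse implications are obtained there, from \cite[Theorem 1]{FL}, when $\B$ is hyperfinite.

Our first result holds for every $\B$ and needs much less cocycle data. For a bounded sequence of operators $a_n$ on $\K_n$, write $a_n\rec b$ if $a_nV_n-V_nb\to0$ and $a_n^*V_n-V_nb^*\to0$ strongly. Call $b$ \emph{reconstructible from $(\A_n)$} if this holds with $a_n\in\A_n$.

\begin{thm}\label{t:main}
Let $(V_n,\A_n)$ be a code over $\B$, and fix a real number $t_0\neq0$. The following are equivalent.
\begin{enumerate}
\item (Operator Recovery) Every element of $\B$ is reconstructible from $(\A_n)$, and every element of $\B'$ from $(\A_n')$.
\item (Cocycle Flow) For every cyclic and separating unit vector $\psi\in\cH$ and every $t\in\R$,
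\begin{equation}\label{e:cc}
V_n[D\om_\Om:D\om_\psi]_t-[D\om_{V_n\Om}:D\om_{V_n\psi}]_tV_n\to0\quad\text{strongly},
\end{equation}
both for the cocycles of $\B,\A_n$ and for those of $\B',\A_n'$.
\item (One Region, One Time) For every such $\psi$, \eqref{e:cc} holds for the cocycles of $\B,\A_n$ at $t=t_0$.
\item (Privacy) For all bounded sequences $a_n\in\A_n$, $a_n'\in\A_n'$ and all $b\in\B$, $b'\in\B'$, the commutators $[V_n^*a_nV_n,b']$ and $[V_n^*a_n'V_n,b]$ tend weakly to $0$.
\end{enumerate}
\end{thm}

For a constant sequence, (4) reads $V^*\A V\subseteq\B$ and $V^*\A'V\subseteq\B'$, which is exact complementary recovery \cite[Theorem 4.7]{CKLT}. So condition (3) sharpens the exact theorem of \cite{CK} as well as the approximate one. The main new implication is $(3)\Rightarrow(4)$. The implication $(2)\Rightarrow(4)$ is in \cite{CK}, whose ultraproduct argument can also be adapted to give $(1)\Rightarrow(2)$. The equivalence of (1) and (4) is a form of the commutant theorem of Haagerup and Winsl\o w \cite{HW1}; compare \cite[Theorem 1]{FL}.

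It remains to pass from operators to channels. Say that $\B$ has \emph{automatic channel recovery} if every code over $\B$ satisfying the conditions of Theorem \ref{t:main} has channel recovery. These are exactly the algebras for which the three conditions of \cite[Theorem 1.2]{CK} are always equivalent. Faulkner and Li \cite{FL} suggested that the passage to channels depends on hyperfiniteness. We confirm this for algebras that are QWEP, that is, quotients of $C^*$-algebras with the weak expectation property.

\begin{thm}\label{t:qwep}
A QWEP algebra $\B$ has automatic channel recovery if and only if it is hyperfinite. If it is not hyperfinite, there is a counterexample in which every $\A_n$ is the hyperfinite type $\mathrm{III}_1$ factor.
\end{thm}

Free group factors are QWEP and not hyperfinite, so the hypothesis in \cite[Theorem 1.2]{CK} cannot simply be deleted. We deduce Theorem \ref{t:qwep} from work of Ando, Haagerup and Winsl\o w \cite{AHW}. The obstruction is known for Connes embeddable tracial algebras; see \cite{AKE}, \cite[Proposition 5.26]{GJNS} and \cite[Theorem 4.2]{Peterson}.

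One would now like to remove the QWEP assumption from Theorem \ref{t:qwep}. Our last result, which takes up most of the paper, is that this is impossible.

\begin{thm}\label{t:example}
There is a non-hyperfinite type $\mathrm{II}_1$ factor with automatic channel recovery.
\end{thm}

By Theorem \ref{t:qwep}, any such factor is a counterexample to Connes' embedding problem. Atkinson and Kunnawalkam Elayavalli \cite{AKE} pointed out that a non-amenable algebra with a lifting property of this kind would be one. Counterexamples are known from $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP} (see also \cite{LIN}) and from the non-hyperlinear groups of Alekseev, Liu and Thom \cite{ALT}. Those results exclude matrix approximations. We must instead correct approximations in arbitrary algebras, where they do exist.

We do not use these results, but our proof borrows the architecture of \cite{MIP}: a test for a tensor code \cite{Tensor,CVY}, a parallel repetition, and a recursion. The recursion takes place in an elementary group over a ring built from the Leavitt algebra. Groups of this kind also occur in OpenAI's 2026 construction of a non-sofic group. The twisting of the ring by Thompson's group is modelled on \cite{BZ}.

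Section \ref{s:prelim} collects preliminaries. Theorems \ref{t:main} and \ref{t:qwep} are proved in Section \ref{s:recovery}, and Theorem \ref{t:example} in Section \ref{s:example}. Section \ref{s:outlook} lists what is left open.

\section{Preliminaries}\label{s:prelim}

\subsection{Relative modular theory}

Inner products are linear in the second variable. We refer to \cite{OP,T2} for the facts below.

Let $\Om$ be cyclic and separating for $\A$. For any vector $\psi$, let $S_\psi$ be the closure of $a\Om\mapsto a^*\psi$ and put $\Delta_\psi=S_\psi^*S_\psi$. Then $S_\psi^*a'\Om=a'^*\psi$ for $a'\in\A'$. If $\psi$ is cyclic and separating, $\A'\Om$ is a core for $S_\psi^*$ and $\Delta_\psi$ is injective. With the convention $0^{it}=0$, the Connes cocycle is
$$u=[D\om_\Om:D\om_\psi]_t=\Delta_\Om^{it}\Delta_\psi^{-it}\in\A.$$
If $s$ is the support of $\om_\psi$, then $u^*\sigma_t^\Om(a)u=\sigma^\psi_t(sas)$. Hence, as in \cite{Bousso,CK},
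\begin{equation}\label{e:kink}
\la u\psi,\sigma_t^\Om(a)u\psi\ra=\la\psi,a\psi\ra,\qquad a\in\A.
\end{equation}

For any von Neumann algebra $\M$ and vectors $\alpha,\beta$ in its Hilbert space, there is a contraction $a\in\M'$ with
\begin{equation}\label{e:uhl}
\norm{a\alpha-\beta}^2\leq\norm{(\om_\alpha-\om_\beta)|_\M}.
\end{equation}
Indeed, write $\alpha=v\alpha_+$ and $\beta=w\beta_+$, where $\alpha_+,\beta_+$ lie in the natural cone of a standard form and $v,w$ are partial isometries intertwining $\M$. Take $a=wv^*$ and use the Powers--St\o rmer inequality.

\subsection{Reconstructible operators}

\begin{lem}\label{l:rec}
The operators reconstructible from $(\A_n)$ form a von Neumann algebra, and its unitaries are reconstructed by unitaries. If $b$ belongs to it, then $[V_n^*a_n'V_n,b]\to0$ weakly for every bounded sequence $a_n'\in\A_n'$.
\end{lem}

\begin{proof}
The relation $\rec$ respects sums, products and adjoints, hence continuous functional calculus. So reconstructible self-adjoint contractions are reconstructed by self-adjoint contractions. By a diagonal argument they form a strongly closed set, and Kaplansky's density theorem gives the first claim. For the second, write a unitary as $e^{ih}$. Finally, if $a_n\rec b$ with $a_n\in\A_n$, then $[V_n^*a_n'V_n,b]$ differs from $V_n^*[a_n',a_n]V_n=0$ by a weakly null sequence.
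\end{proof}

\subsection{Tracial estimates}\label{s:tracial}

A \emph{tracial algebra} is a von Neumann algebra $\M$ with a faithful normal tracial state $\tau$, and $\norm{x}_2=\tau(x^*x)^{1/2}$. Every $x\in\M$ is within $\norm{1-x^*x}_2$ of a unitary. Every unitary $u$ is within $\norm{1-u^2}_2$ of a \emph{symmetry}, that is, a self-adjoint unitary.

For self-adjoint $x,y$ and $z\in L^2$, also for a semifinite trace, left multiplication by $x$ and right multiplication by $y$ have a joint spectral measure $\nu$ of mass $\norm{z}_2^2$ \cite{Connes}:
\begin{equation}\label{e:joint}
\norm{f(x)z-zf(y)}_2^2=\int|f(\lambda)-f(\lambda')|^2\,d\nu(\lambda,\lambda').
\end{equation}
Thus $\norm{[f(x),z]}_2\leq\mathrm{Lip}(f)\norm{[x,z]}_2$. Passing to off-diagonal $2\times2$ matrices gives the Araki--Yamagami inequality $\norm{\,|x|-|y|\,}_2\leq\sqrt2\norm{x-y}_2$ for arbitrary $x,y$.

We also use de la Salle's orthogonalization theorem \cite[Theorem 1.2]{dlS}. If finitely many $H_i\geq0$ in $\M$ have sum $1$, there are projections $P_i\in\M$ with sum $1$ such that
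\begin{equation}\label{e:orth}
\sum_i\norm{H_i-P_i}_2^2\leq10\Big(1-\sum_i\tau(H_i^2)\Big).
\end{equation}

\section{Recovery from cocycles at a single time}\label{s:recovery}

\subsection{Operator recovery}

\begin{proof}[Proof of Theorem \ref{t:main}]
$\bm{(1)\Rightarrow(2)}$: Let $\psi$ be cyclic and separating. Regard the graphs of $S=S_\psi$ and $S_n=S_{V_n\psi}$ as closed real subspaces. If $a_n\rec b$ with $a_n\in\A_n$, the vector $(V_nb\Om,V_nb^*\psi)$ is asymptotic to $(a_nV_n\Om,a_n^*V_n\psi)$, which lies in the graph of $S_n$. The vectors $(-b'^*\psi,b'\Om)$, $b'\in\B'$, are dense in the orthogonal complement of the graph of $S$. In the same way, their images are asymptotic to vectors orthogonal to the graph of $S_n$. Hence $V_n\oplus V_n$ asymptotically intertwines the graph projections. Their upper left entries give
$$r_n:=(1+\Delta_{V_n\psi})^{-1}\rec r:=(1+\Delta_\psi)^{-1}.$$
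Let $f$ be bounded on $[0,1]$ and continuous on $(0,1)$. For $g\in C_c(0,1)$ we have $g(r_n)\rec g(r)$ and $(fg)(r_n)\rec(fg)(r)$, so $f(r_n)V_n-V_nf(r)\to0$ on the range of $g(r)$. These ranges span a dense subspace, since $0$ and $1$ are not eigenvalues of $r$. Therefore $f(r_n)\rec f(r)$, and in particular $\Delta_{V_n\psi}^{it}\rec\Delta_\psi^{it}$. Using this for $\psi$ and for $\Om$ proves \eqref{e:cc}. The hypothesis is symmetric in $\B$ and $\B'$, so (2) follows.

$\bm{(2)\Rightarrow(3)}$ is immediate.

$\bm{(3)\Rightarrow(4)}$: We begin with two observations. Rescaling $\psi$ multiplies both cocycles by the same phase, so $\psi$ need not be normalized. Also, if $a_n$ are contractions, $u$ is unitary and $a_nV_n-V_nu\to0$ strongly, then $a_n\rec u$, because
\begin{equation}\label{e:adj}
\norm{a_n^*V_nu\xi-V_n\xi}^2\leq2\norm{\xi}^2-2\,\mathrm{Re}\la V_nu\xi,a_nV_n\xi\ra\to0.
\end{equation}
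So all the bulk cocycles in (3) are reconstructible from $(\A_n)$.

Let $p\neq0,1$ be a projection in $\B$ and put $p'=JpJ$, where $J$ is the modular conjugation of $\Om$. Let $\xi,\eta$ be the vectors in the natural cone representing $\om_\Om(p\cdot p)$ and $\om_\Om((1-p)\cdot(1-p))$. Then
$$\overline{\B'\xi}=p\cH,\quad\overline{\B\xi}=p'\cH,\quad\overline{\B'\eta}=(1-p)\cH,\quad\overline{\B\eta}=(1-p')\cH.$$
For $z\in\C\setminus\{0\}$ the vector $\psi_z=z\xi+\eta$ is therefore cyclic and separating. On $\B$ it defines $|z|^2\om_\xi+\om_\eta$, a sum with orthogonal supports. So its cocycle $u_z=[D\om_\Om:D\om_{\psi_z}]_{t_0}$ satisfies
\begin{equation}\label{e:uz}
u_z=u_1\big(|z|^{-2it_0}p+1-p\big).
\end{equation}
As $t_0\neq0$, it follows that $p$ is reconstructible. By Lemma \ref{l:rec}, so is every element of $\B$, and the part of (4) concerning $\A_n'$ holds.

Now let $T$ be a weak subsequential limit of $V_n^*a_nV_n$, with $a_n\in\A_n$ bounded. We must show that $T\in\B$. Along a further subsequence, $V_n^*\sigma^{V_n\Om}_{t_0}(a_n)V_n$ has a weak limit $\widetilde T$. Apply \eqref{e:kink} in $\A_n$ to $V_n\psi_z$ and use (3). In the limit,
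$$\la\psi_z,T\psi_z\ra=\la u_z\psi_z,\widetilde Tu_z\psi_z\ra.$$
Put $z=\lambda e^{i\theta}$ and compare the coefficients of $e^{i\theta}$. By \eqref{e:uz},
$$\la\eta,T\xi\ra=\lambda^{-2it_0}\la u_1\eta,\widetilde Tu_1\xi\ra\qquad\text{for all }\lambda>0.$$
Hence $\la\eta,T\xi\ra=0$. Since $\B$ is reconstructible, $bTc$ is a limit of the same kind for all $b,c\in\B$. Thus $(1-p')Tp'=0$ for every projection $p'\in\B'$, and $T\in\B$.

$\bm{(4)\Rightarrow(1)}$: Let $u\in\B$ be unitary, and let $(e_i)$ be an orthonormal basis of $\cH$. For fixed $m$, consider the vectors $\alpha_n=(V_ne_i)_{i\leq m}$ and $\beta_n=(V_nue_i)_{i\leq m}$ in $\K_n\ten\C^m$. Since (4) holds for all bounded sequences, $\om_{\alpha_n}-\om_{\beta_n}\to0$ in norm on $\A_n'\ten M_m$. By \eqref{e:uhl} there are contractions $a_n\in\A_n$ with $(a_nV_n-V_nu)e_i\to0$ for $i\leq m$. A diagonal argument and \eqref{e:adj} show that $u$ is reconstructible. The same argument applies to $\B'$.
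\end{proof}

\begin{rem}
The cocycle conditions need only the reference state $\Om$. This is not so for relative entropy, and condition (3) of \cite[Theorem 1.1]{CK} should be read with varying reference states, as in \cite{KK}. Indeed, let $\A=\B=M_2\ten1$ on $\C^2\ten\C^2$, let $V$ be the flip, and let $\Om$ be maximally entangled. The two marginals of a pure state have the same entropy. So $V$ preserves the relative entropy of every $\psi$ with respect to $\Om$, in both regions. Yet $V^*\A V=\B'$.
\end{rem}

\subsection{Channel recovery for QWEP algebras}

\begin{proof}[Proof of Theorem \ref{t:qwep}]
Hyperfinite algebras have automatic channel recovery by \cite[Theorem 1.2]{CK}. Suppose that $\B$ is QWEP and not hyperfinite.

By \cite[Theorem 1.1]{AHW}, $\B$ is a limit of injective factors $\A_n$ on $\cH$ in the Effros--Mar\'echal topology. They can be taken of type $\mathrm{III}_1$ \cite[Theorem 2.10]{HW2}. By \cite[Theorems 2.8 and 3.5]{HW1}, every element of $\B$ is then the strong$^*$ limit of a bounded sequence in $\A_n$, and likewise for the commutants. Cyclic and separating vectors for $\A_n$ are dense, so there are unitaries $V_n$ on $\cH$ with $\norm{V_n-1}\to0$ and $V_n\Om$ cyclic and separating for $\A_n$. This code satisfies condition (1) of Theorem \ref{t:main}.

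Fix a free ultrafilter. By condition (4), the weak limit of $V_n^*a_nV_n$ along it defines a unital completely positive map $\mathcal{E}:\prod_n\A_n\to\B$. Recovery channels would give a unital completely positive map $(R_n):\B\to\prod_n\A_n$ with $\mathcal{E}\circ(R_n)=\mathrm{id}_\B$. As $\prod_n\A_n$ is injective, $\B$ would be injective, hence hyperfinite \cite{Connes}. This is a contradiction.
\end{proof}

\section{A non-hyperfinite algebra with automatic channel recovery}\label{s:example}

In this section rings are unital $\F_2$-algebras, and $\gc{x}{y}=xyx^{-1}y^{-1}$. The Steinberg group $\St_N(Q)$ of a ring $Q$ has generators $x_{ij}(r)$, for $i\neq j$ in $\{1,\dots,N\}$ and $r\in Q$, and relations
\begin{gather*}
x_{ij}(r)x_{ij}(r')=x_{ij}(r+r'),\qquad \gc{x_{ij}(r)}{x_{jq}(r')}=x_{iq}(rr')\quad(i\neq q),\\
\gc{x_{ij}(r)}{x_{pq}(r')}=1\quad(j\neq p,\ i\neq q).
\end{gather*}
It maps onto the group $E_N(Q)$ generated by the elementary matrices $e_{ij}(r)$. If $Q$ is finitely presented and $N\geq4$, then $\St_N(Q)$ is finitely presented \cite[Theorem 3]{KM}.

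Our factor is the group von Neumann algebra of $G=\bigcup_NE_N(R)$, for the ring $R$ defined in \S\ref{s:group}. Its key property is the following.

\begin{thm}\label{t:stable}
Let $\M_n$ be tracial algebras and $\cN_n=\M_n\bar\ten\B(\ell^2)$. Let $\pi_n:G\to\U(\M_n)$ be maps with $\norm{\pi_n(gh)-\pi_n(g)\pi_n(h)}_2\to0$ for all $g,h\in G$. Then there are projections $q_n\in\cN_n$ of finite trace and homomorphisms $\rho_n:G\to\U(q_n\cN_nq_n)$ such that
$$\norm{\rho_n(g)-\pi_n(g)\ten e_{11}}_2\to0,\qquad g\in G.$$
\end{thm}

The proof reduces the error of an approximate representation repeatedly. The group $G$ contains $d^k$ commuting conjugates of any finitely generated subgroup. In \S\ref{s:tensor}--\ref{s:reduce} we represent all of them simultaneously, at a cost polynomial in $d$ \emph{with an exponent independent of $k$}. Averaging over all copies but one then leaves an error $O(d^{-k/4})$ on that one.

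\subsection{The group}\label{s:group}

The Leavitt algebra $L$ is generated by $s_0,s_1,t_0,t_1$ subject to $t_is_j=\delta_{ij}$ and $s_0t_0+s_1t_1=1$. It is simple with centre $\F_2$ \cite{AAS}.

Let $\mathbb{D}_j$ be the set of dyadic rationals in $(0,j)$. Let $F_j$ be the group of piecewise linear homeomorphisms of $[0,\infty)$ supported in $[0,j]$, with finitely many breakpoints, all dyadic, and slopes powers of $2$. This is a copy of Thompson's group $F$. It is finitely presented, it is transitive on increasing pairs in $\mathbb{D}_j$, and its point stabilizers in $\mathbb{D}_j$ are finitely generated \cite{CFP}. Let $F_j$ permute tensor factors, and form the skew group rings
$$R_j=L^{\ten\mathbb{D}_j}\rtimes F_j,\qquad R=\bigcup_{j\geq1}R_j.$$
The factors indexed by dyadics in $(j,j+1)$ are infinitely many commuting copies of $L$, and they commute with $R_j$.

\begin{lem}\label{l:ring}
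Each $R_j$ is finitely presented, $R$ is simple, and there is a homomorphism $R\to R_{j+1}$ which is the identity on $R_j$.
\end{lem}

\begin{proof}
To present $R_j$, take presentations of $F_j$ and of the factor $L$ at one point $x$. Require that this factor commute with generators of the stabilizer of $x$, and with its conjugate by one element moving $x$ to the right. By transitivity, these finitely many relations suffice.

The tensor product of all the copies of $L$ is simple. An inner automorphism of it fixes all but finitely many factors, so every nontrivial element of $\bigcup_jF_j$ acts by an outer automorphism. The skew group ring of a simple ring by such an action is simple \cite[Theorem 2.3]{Mont}.

Finally, let $\phi:[0,\infty)\to[0,j+1)$ be the identity on $[0,j]$, and map $[j+m,j+m+1]$ affinely onto $[j+1-2^{-m},j+1-2^{-m-1}]$ for $m\geq0$. Moving tensor factors by $\phi$ and conjugating homeomorphisms by $\phi$ gives the required homomorphism.
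\end{proof}

\begin{lem}\label{l:conj}
Let $s,t\in Q$ satisfy $ts=1$. There is $w\in\St_{2N}(Q)$, given by a fixed word in the $x_{pq}(1),x_{pq}(s),x_{pq}(t)$, with $wx_{ij}(r)w^{-1}=x_{ij}(srt)$ for all $i,j\leq N$ and $r\in Q$.
\end{lem}

\begin{proof}
Put $i'=i+N$ and $w(s,t)=\prod_{i\leq N}x_{ii'}(s)x_{i'i}(t)x_{ii'}(s)$. On each pair of indices $(i,i')$, its matrix is the involution
\begin{equation}\label{e:matrix}
\begin{pmatrix}1+st&s\\t&0\end{pmatrix},
\end{equation}
which conjugates $\mathrm{diag}(0,r)$ to $\mathrm{diag}(srt,0)$. So $w=w(s,t)w(1,1)$ satisfies the identity at the level of matrices. The subgroup generated by the $x_{pq}(\cdot)$ with $p\in\{i,i'\}$ and $q\in\{j,j'\}$ is normalized by each factor of $w$, and it maps injectively to matrices. Hence the identity holds in $\St_{2N}(Q)$.
\end{proof}

\begin{lem}\label{l:group}
\begin{enumerate}
\item For $N\geq3$ and $j\geq1$ there is a homomorphism $G\to\St_{2N+2}(R_{j+1})$ sending $e_{pq}(r)$ to $x_{pq}(r)$ whenever $p,q\leq N$ and $r\in R_j$.
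\item The group $G$ is simple and non-amenable. Every tracial state on $C^*(G)$ is a convex combination of the trivial and the regular trace.
\end{enumerate}
\end{lem}

\begin{proof}
Given $l$, choose a copy of $L$ in $R$ commuting with $R_l$. For $m\geq3$ define $\theta_0,\theta_1:\St_m(R_l)\to\St_m(R)$ by $\theta_i(x_{pq}(r))=x_{pq}(s_irt_i)$. Their images commute. For opposite pairs of indices, this follows by writing $x_{qp}(s_1rt_1)=\gc{x_{qa}(s_1rt_1)}{x_{ap}(s_1t_1)}$ with a third index $a$. Since $r=s_0rt_0+s_1rt_1$, the image in $\St_m(R)$ of any $z\in\St_m(R_l)$ is $\theta_0(z)\theta_1(z)$. By Lemma \ref{l:conj}, both factors are conjugate to $z$ in $\St_{2m}(R)$.

(1) Suppose that $z$ has trivial matrix. For $q>m$, it normalizes the subgroup of $\St_{2m}(R)$ generated by the $x_{pq}(\cdot)$ with $p\leq m$. That subgroup maps injectively to matrices, so $z$ centralizes it. Likewise $z$ commutes with the $x_{qp}(\cdot)$, and so it is central in $\St_{2m}(R)$. There we get $z=\theta_0(z)\theta_1(z)=z^2$, so $z=1$. Thus $e_{pq}(r)\mapsto x_{pq}(r)$ defines a homomorphism $E_m(R)\to\St_{2m}(R)$.

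Next, put $\sigma_p=\tau_p=1$ for $p\leq N$, and $\sigma_p=s_1^ps_0$, $\tau_p=t_0t_1^p$ for $p>N$. Then $\tau_p\sigma_q=\delta_{pq}$ for $p,q>N$. Send a matrix entry $r$ in position $(p,q)$ to the entry $\sigma_pr\tau_q$ in position $(\min(p,N+1),\min(q,N+1))$. This map is additive and multiplicative on finitely supported matrices, so it induces a homomorphism on $G$. Its image lies in $E_{N+1}(R)$, because the $e_{1p}(r)$ and $e_{p1}(r)$ generate $G$. Using Lemma \ref{l:ring} for the last arrow, compose
$$G\to E_{N+1}(R)\to\St_{2N+2}(R)\to\St_{2N+2}(R_{j+1}).$$

(2) By Bass' theorem \cite[Theorem 3.1]{Bass}, a normal subgroup of $G$ lies between the relative elementary group and the principal congruence subgroup of some ideal of $R$. As $R$ is simple, so is $G$. It contains the non-amenable group $SL_3(\F_2[s_0])$.

Let $\chi$ be an extremal trace and $g\in E_m(R_l)$. Let $g^{(i)}$ be the copy of $g$ in the $i$-th diagonal block of size $m$. For $i\geq2$, the matrix \eqref{e:matrix} for $s_1,t_1$, acting on blocks $1$ and $i$, commutes with $\theta_0(g)$ and conjugates $\theta_1(g)$ to $g^{(i)}$. So $g$ is conjugate to $\theta_0(g)g^{(i)}$. The $g^{(i)}$ are conjugates of $g$ which eventually commute with any given element. In the factor representation of $\chi$ they therefore converge weakly to the scalar $\chi(g)$. Hence $\chi(g)=\chi(\theta_0(g))\chi(g)=\chi(g)^2$. Thus $\chi$ is the indicator function of a normal subgroup, and it is trivial or regular.
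\end{proof}

\subsection{Rounding multilinear families}\label{s:tensor}

Let $\V=\F_2^d$ with $d\geq2$. We evaluate functions on $\V^{\ten k}$ at $a\in\V^k$ by means of the pure tensor $a_1\ten\cdots\ten a_k$. By induction on $k$, a nontrivial character of $\V^{\ten k}$ equals $-1$ on at least a fraction $2^{-k}$ of $\V^k$. So every unitary representation $U$ of $\V^{\ten k}$ satisfies
\begin{equation}\label{e:gap}
\norm{U(x)\xi-\xi}^2\leq2^k\,\E_{a\in\V^k}\norm{U(a)\xi-\xi}^2,\qquad x\in\V^{\ten k}.
\end{equation}

Call a family $f(a)$, $a\in\V^k$, of symmetries in a tracial algebra $\M$ \emph{$\ep$-multilinear} if $\norm{[f(a),f(b)]}_2\leq\ep$ for all $a,b$ and, in each variable,
$$\norm{f(\dots,v,\dots)f(\dots,v',\dots)-f(\dots,v+v',\dots)}_2\leq\ep.$$
The next result is a version of the soundness of the tensor code test \cite{Tensor}. We follow the scheme of self-improvement and pasting used there. The proof is short because we allow arbitrary dependence on $k$. In this subsection, implied constants depend only on $k$.

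\begin{prop}\label{p:tensor}
If $f$ is $\ep$-multilinear, there is a homomorphism $\rho:\V^{\ten k}\to\U(\M)$ with $\norm{f(a)-\rho(a)}_2=O(d^2\ep)$ for all $a\in\V^k$. For $k=1$ the bound is $O(\ep)$.
\end{prop}

\begin{proof}
A \emph{measurement} is a finite family $(h_\mu)$ in $\M$ with $\sum h_\mu^*h_\mu=1$. Two measurements $(h_\mu)$ and $(g_\theta)$ define a probability distribution $\norm{h_\mu g_\theta^*}_2^2$ on pairs $(\mu,\theta)$. For $y=y^*$ and real numbers $\alpha_\mu,\beta_\theta$ we have $(\beta_\theta-\alpha_\mu)h_\mu g_\theta^*=h_\mu(y-\alpha_\mu)g_\theta^*-h_\mu(y-\beta_\theta)g_\theta^*$. So each of the three numbers
\begin{equation}\label{e:triangle}
\Big(\sum_\mu\norm{h_\mu(y-\alpha_\mu)}_2^2\Big)^{1/2},\quad
\Big(\sum_\theta\norm{g_\theta(y-\beta_\theta)}_2^2\Big)^{1/2},\quad
\Big(\sum_{\mu,\theta}|\alpha_\mu-\beta_\theta|^2\norm{h_\mu g_\theta^*}_2^2\Big)^{1/2}
\end{equation}
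is at most the sum of the other two. The bound on the third remains true if $\mu$ is restricted to a subset.

\textbf{Step 1: reduction to measurements.} Suppose that a measurement $(h_\mu)$ and characters $\chi_\mu$ of $\V^{\ten k}$ satisfy
\begin{equation}\label{e:goal}
\sum_\mu\norm{h_\mu(f(a)-\chi_\mu(a))}_2^2\leq\eta^2,\qquad a\in\V^k.
\end{equation}
Put $H_\chi=\sum_{\chi_\mu=\chi}h_\mu^*h_\mu$. Apply \eqref{e:triangle} to two copies of $(h_\mu)$ and average over $a$. This gives $\sum_{\chi\neq\chi'}\tau(H_\chi H_{\chi'})\leq2^k\eta^2$. Expanding the squares in \eqref{e:orth}, we obtain projections $P_\chi$ with sum $1$ and $\sum_{\chi\neq\chi'}\tau(P_\chi H_{\chi'})=O(\eta^2)$. By \eqref{e:triangle} again, $\rho(x)=\sum_\chi\chi(x)P_\chi$ satisfies $\norm{f(a)-\rho(a)}_2=O(\eta)$.

For $k=1$ take $h_\chi=\E_b\,\chi(b)f(b)$, as in \cite{NV}. By Parseval's identity this is a measurement, and the sum in \eqref{e:goal} equals $\E_b\norm{f(b)f(a)-f(a+b)}_2^2\leq\ep^2$.

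Now assume the result for $k$, and let $f$ be $\ep$-multilinear on $\V^k\times\V$. Put $\delta=d^2\ep$ and $\gamma=\ep\log d$. We will prove \eqref{e:goal} for $k+1$, with $\eta=O(\delta)$.

\textbf{Step 2: smoothing a slice.} Fix $v\in\V$. By induction there is a homomorphism $\rho_v=\sum_\chi\chi(\cdot)P_\chi$ of $\V^{\ten k}$ within $O(\delta)$ of $f(\cdot,v)$. Consider the Hilbert space of tuples $Z=(Z_\chi)$ in $L^2(\M)$, and on it the symmetries
$$U(a)Z=\big(\chi(a)Z_\chi f(a,v)\big)_\chi,\quad a\in\V^k,\qquad U'(b)Z=\big(f(b)Z_\chi f(b)\big)_\chi,\quad b\in\V^{k+1}.$$
They preserve the symmetric convex set $\mathcal{X}$ of tuples with $\sum Z_\chi^*Z_\chi\leq1$ and $\sum Z_\chi Z_\chi^*\leq1$. On $\mathcal{X}$, up to $O(\ep)$, all these symmetries commute and both families are multilinear. The tuple $P=(P_\chi)$ lies in $\mathcal{X}$, and $\norm{(1-U(a))P}=\norm{f(a,v)-\rho_v(a)}_2=O(\delta)$. By Parseval's identity and \eqref{e:gap} for the conjugation action of $\rho_v$,
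$$\norm{(1-U'(b))P}^2=\E_{x\in\V^{\ten k}}\norm{[\rho_v(x),f(b)]}_2^2=O(\delta^2).$$

Let $T=\E_a(1+U(a))/2$, so $0\leq T\leq1$. Suppose $y\in2\mathcal{X}$ and $U(a)y=-y$. For a uniformly random $a'\in\V^k$, write $a_l=a'_l+(a_l+a'_l)$ in each variable. Up to $O(\ep)$, this expresses $U(a)$ as a product of $2^k$ symmetries with uniformly distributed arguments. Hence
$$2\norm{y}\leq2^k\,\E_{a'}\norm{(1-U(a'))y}+O(\ep).$$
So either $\norm{y}=O(\ep)$, or $\E_{a'}\norm{(1-U(a'))y}^2\geq4^{-k}\norm{y}^2$. Moreover $\norm{Ty}^2\leq\la y,Ty\ra=\norm{y}^2-\frac14\E_{a'}\norm{(1-U(a'))y}^2$. In both cases
$$\norm{Ty}\leq\lambda\norm{y}+O(\ep),\qquad\lambda=(1-4^{-k-1})^{1/2}.$$
Apply this to $y_j=(1-U(a))T^jP$, for which $\norm{y_{j+1}-Ty_j}=O(\ep)$. We get $\norm{y_j}=O(\lambda^j\delta+\ep)$, uniformly in $a$. For a suitable $m=O(\log d)$, it follows that $\norm{(1-U(a))T^mP}=O(\ep)$. Summing the increments $T^{j+1}P-T^jP$ gives $\norm{T^mP-P}=O(\delta+m\ep)=O(\delta)$.

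Repeat the argument with $U'$ in place of $U$, starting from $T^mP$. Each of the $O(\log d)$ steps adds $O(\ep)$ to the error for $U(a)$. We obtain $Z\in\mathcal{X}$ with
\begin{equation}\label{e:smooth}
\norm{Z-P}=O(\delta),\qquad\norm{(1-U(a))Z}=O(\gamma),\qquad\norm{(1-U'(b))Z}=O(\gamma).
\end{equation}

Put $Y=\sum Z_\chi^*Z_\chi$. Viewing $Z$ and $P$ as column contractions, we see that $\norm{1-Y}_2=O(\delta)$ and $\norm{[Y,f(b)]}_2=O(\gamma)$. Define positive operators
$$K_\chi=|Z_\chi(2-Y)^{1/2}|,\qquad K_\perp=1-Y.$$
They form a measurement, since $Y(2-Y)+(1-Y)^2=1$. By \eqref{e:smooth} and the Lipschitz estimates of \S\ref{s:tracial}, for all $a$ and $b$,
\begin{equation}\label{e:K}
\norm{K_\perp}_2^2=O(\delta^2),\quad
\sum_{\chi}\norm{K_\chi(f(a,v)-\chi(a))}_2^2=O(\gamma^2),\quad
\sum_{\alpha}\norm{[K_\alpha,f(b)]}_2^2=O(\gamma^2),
\end{equation}
where $\alpha$ runs over the characters and $\perp$. The larger error $\delta$ now occurs only in the probability of the failure outcome $\perp$.

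\textbf{Step 3: pasting slices.} Choose $v_1,\dots,v_{8d}\in\V$ such that every nonzero linear functional is nonzero on at least $2d$ of them. By Hoeffding's inequality, a random choice fails with probability at most $2^de^{-d}<1$. After fewer than $2d$ deletions, these vectors still span $\V$.

Let $K^i$ be the measurement of Step 2 for $v_i$, and form the measurement
$$h_\mu=K^{8d}_{\mu_{8d}}\cdots K^1_{\mu_1},\qquad\mu=(\mu_1,\dots,\mu_{8d}).$$
Its factors are self-adjoint. So in a sum of squared $2$-norms over all outcomes, factors at either end of a product can be dropped. In particular $\mu_i=\perp$ has probability $\norm{K^i_\perp}_2^2$. By Markov's inequality, the probability of at least $2d$ failures is $O(\delta^2)$. Moving $f(a,v_i)$ past $K^1,\dots,K^{i-1}$ and using \eqref{e:K}, we also get
\begin{equation}\label{e:acc}
\sum_{\mu:\,\mu_i\neq\perp}\norm{h_\mu(f(a,v_i)-\mu_i(a))}_2^2=O(d^2\gamma^2).
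\end{equation}
If $\mu$ has fewer than $2d$ failures, choose a basis of $\V$ among the $v_i$ with $\mu_i\neq\perp$. Define a character of $\V^{\ten k}\ten\V$ by $\chi_\mu(x\ten v_i)=\mu_i(x)$ on this basis. For the other $\mu$, let $\chi_\mu$ be trivial.

Fix $a\in\V^k$. The case $k=1$ gives a measurement $(g_\theta)$, indexed by the characters of $\V$, with $\sum_\theta\norm{g_\theta(f(a,v)-\theta(v))}_2^2\leq\ep^2$ for all $v$. By \eqref{e:acc} and \eqref{e:triangle}, the probability that $\mu_i\neq\perp$ and $\mu_i(a)\neq\theta(v_i)$ is $O(d^2\gamma^2)$. Hence the characters $\chi_\mu(a,\cdot)$ and $\theta$ differ with probability $O(\delta^2+d^3\gamma^2)=O(\delta^2)$. A last use of \eqref{e:triangle} gives \eqref{e:goal} at every $(a,v)$.
\end{proof}

\begin{lem}\label{l:extend}
Let $\alpha,\beta:\V^{\ten k}\to\U(\M)$ be multiplicative up to $\delta$, uniformly in $\norm{\cdot}_2$. If they agree up to $\delta$ on pure tensors, they agree up to $O(\delta)$ everywhere.
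\end{lem}

\begin{proof}
Their values are $O(\delta)$-close to symmetries. By the case $k=1$ of Proposition \ref{p:tensor}, for the space $\V^{\ten k}$, we may replace them by homomorphisms. Apply \eqref{e:gap} to $U(x)\xi=\alpha(x)\xi\beta(x)$ and $\xi=1$.
\end{proof}

\subsection{Approximate Steinberg relations}

Fix a set of at least five indices. A \emph{root family} is a family $u=(u_{ij})_{i\neq j}$ of unitaries in $\M$. The distance between two families is the largest $2$-norm distance between corresponding entries. Let $0$ be the family with all entries $1$, and put
$$(u+v)_{ij}=u_{ij}v_{ij},\qquad(uv)_{ij}=\gc{u_{ip}}{v_{pj}},$$
where $p$ is the least index other than $i,j$. Both operations are Lipschitz. A set of root families is \emph{$\delta$-compatible} if, for all members $u,v$, the following hold up to $\delta$:
\begin{enumerate}
\item[(a)] $u_{ij}$ commutes with $v_{pq}$ whenever $j\neq p$ and $i\neq q$;
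\item[(b)] $\gc{u_{ip}}{v_{pj}}$ does not depend on $p\notin\{i,j\}$;
\item[(c)] $u+u=0$.
\end{enumerate}
The next lemma is the kind of computation that underlies \cite{KM}.

\begin{lem}\label{l:root}
There is an absolute constant $C$ with the following property. The members of a $\delta$-compatible set satisfy the axioms of an associative $\F_2$-algebra up to $C\delta$. Adjoining all sums and products of two members gives a $C\delta$-compatible set.
\end{lem}

\begin{proof}
We argue with $\delta=0$. Each conclusion will use a bounded number of hypotheses, so the general case follows from bi-invariance of the $2$-norm.

If a family $w$ satisfies (a) with $u$ and with $v$, then it does so with $u+v$. It also does so with $uv$: write $(uv)_{ij}=\gc{u_{im}}{v_{mj}}$ with $m\notin\{i,j,p,q\}$. Repeating this remark gives (a) for all families that occur below.

The identities $\gc{x}{yz}=\gc{x}{y}\,y\gc{x}{z}y^{-1}$ and $\gc{xy}{z}=x\gc{y}{z}x^{-1}\gc{x}{z}$ now give both distributive laws, for every choice of middle index. So (b) passes to sums. Addition is commutative by (a), and (c) passes to sums and, by distributivity, to products.

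For distinct $i,m,p,j$, put $x=u_{im}$, $y=v_{mp}$ and $z=w_{pj}$. Then $x$ commutes with $z$, and $\gc{y}{z}=(vw)_{mj}$ commutes with $z$ and with $\gc{x}{y}=(uv)_{ip}$. Hence
$$x\gc{y}{z}x^{-1}=\gc{\gc{x}{y}y}{z}=\gc{\gc{x}{y}}{z}\,\gc{y}{z},$$
that is,
$$\gc{u_{im}}{(vw)_{mj}}=\gc{(uv)_{ip}}{w_{pj}}.$$
There are at least three indices other than $i,j$, so neither side depends on $m$ or $p$. This proves associativity, and (b) for a product paired with an original member, in either order. The computation used only (a), and (b) for the pairs $(u,v)$ and $(v,w)$. It may therefore be repeated with $w$ a product, which gives (b) for two products.
\end{proof}

We will use Lemma \ref{l:root} as follows. Suppose that finitely many $\delta$-compatible families satisfy finitely many polynomial relations up to $\delta$. Then any fixed ring-theoretic consequence of these relations holds up to $O(\delta)$, with a constant depending only on its derivation.

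\subsection{Reducing the error}\label{s:reduce}

Let $\cN$ be the tensor product of a tracial algebra with $\B(\ell^2)$, with its trace $\Tr$. An \emph{$\ep$-representation} $(p,\pi)$ of a finite group presentation consists of a projection $p\in\cN$ of finite trace and a unitary $\pi(s)\in p\cN p$ for each generator $s$, such that the value of each relator is within $\ep$ of $p$ in $2$-norm.

\begin{prop}\label{p:reduce}
There is an absolute constant $k$ with the following property. Let $Q$ be a finitely presented ring, $N\geq4$, and
$$\Gamma=\St_N(Q),\qquad\Gamma^+=\St_{2N}(Q\ten L^{\ten k}).$$
Fix finite presentations in which the generators of $\Gamma$ are distinct elements $x_{ij}(r)$, $r\neq0$, and are among the generators of $\Gamma^+$. Let $\ep$ be sufficiently small, and let $(p,\pi)$ be an $\ep$-representation of $\Gamma^+$ with $\frac12\leq\Tr(p)\leq2$. Then there is an $O(\ep^2)$-representation $(p',\pi')$ of $\Gamma$ with
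$$\norm{p-p'}_2=O(\ep^{1/2}),\qquad\norm{\pi(s)-\pi'(s)}_2=O(\ep^{1/2})$$
for all generators $s$ of $\Gamma$. The implied constants and the threshold for $\ep$ depend only on the presentations.
\end{prop}

\begin{proof}
We work in $\M=p\cN p$ with its normalized trace. The values of $k$ and $d=2^m$ are chosen at the end. Implied constants may depend on $k$ and on the presentations, but never on $d$.

Choose a finite set $\mathcal{S}\subseteq Q$, containing $1$ and the coefficients of the generators, such that the relators of $\Gamma$ follow from the Steinberg relations with all coefficients in $\mathcal{S}$. Regard $\V=\F_2^d$ as the ring of functions on $\{0,1\}^m$. Then $\V^{\ten k}$ is the ring of functions on a set with $n=d^k$ points, and we identify its elements with subsets.

\textbf{Step 1: pure tensors.} Let $y$ lie in $\mathcal{S}$, or be one of the four generators of one of the $k$ copies of $L$. Put $\hat y=(\pi(x_{ij}(y)))_{i,j\leq2N}$, evaluating $\pi$ on fixed words. These \emph{base families} are $O(\ep)$-compatible. They satisfy any fixed relation of $Q\ten L^{\ten k}$ up to $O(\ep)$.

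In each copy of $L$, define families $D(v)$, $S_I$, $T_I$ of level $m$, for $v\in\V$ and $I\in\{0,1\}^m$, by recursion. At level $0$ put $D(0)=0$ and $D(1)=S_\emptyset=T_\emptyset=\hat1$. With $v^i$ the restriction of $v$ to strings beginning with $i$, put
$$D(v)=\hat s_0D(v^0)\hat t_0+\hat s_1D(v^1)\hat t_1,\qquad S_{iI}=\hat s_iS_I,\qquad T_{iI}=T_I\hat t_i.$$
Products are bracketed from the left. Let $\ep_m$ be the largest error in the following statements about the base families and the families of level $m$:
\begin{itemize}
\item together they are compatible, and $\hat1$ is a unit for them;
\item $uv=vu$ whenever $u$ and $v$ belong to different tensor factors of $Q\ten L^{\ten k}$;
\item in each copy of $L$, the Leavitt relations hold, and
$$D(v)+D(v')=D(v+v'),\quad D(v)D(v')=D(vv'),\quad T_IS_I=\hat1,\quad S_IT_I=D(\{I\}).$$
\end{itemize}
By Lemma \ref{l:root}, each statement at level $m+1$ follows from a bounded number of statements at level $m$. It concerns at most three new families, and its derivation is one of finitely many, independent of $m,k,N$ and $Q$. Hence $\ep_{m+1}\leq2^c\ep_m$ for an \emph{absolute} positive integer $c$, and $\ep_m=O(d^c\ep)$.

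For $r\in\mathcal{S}$ and $a\in\V^k$ put $X(r,a)=\hat r\,D^1(a_1)\cdots D^k(a_k)$, where the superscript indicates the copy of $L$. By Lemma \ref{l:root}, the following hold up to $O(d^c\ep)$. These families are compatible and multilinear in $a$. Moreover, whenever the coefficients lie in $\mathcal{S}$,
\begin{equation}\label{e:X}
X(r,a)+X(r',a)=X(r+r',a),\qquad X(r,a)X(r',a')=X(rr',aa').
\end{equation}
For a point $I=(I_1,\dots,I_k)$, put $S=\prod_lS^l_{I_l}$ and $T=\prod_lT^l_{I_l}$. With the same accuracy, $TS=\hat1$ and $X(r,\{I\})=S\hat rT$. The identity of Lemma \ref{l:conj} over $\F_2\la r,s,t\ra/(ts-1)$ follows from finitely many Steinberg relations. So there is a unitary $w_I\in\M$ with
\begin{equation}\label{e:point}
\norm{X(r,\{I\})_{ij}-w_I\hat r_{ij}w_I^*}_2=O(d^c\ep),\qquad i,j\leq N,\ r\in\mathcal{S}.
\end{equation}

\textbf{Step 2: all subsets.} Put $\delta=d^{c+2}\ep$, and write $\approx$ for equality up to $O(\delta)$ in $2$-norm. Round the $X(r,a)_{ij}$ to symmetries and apply Proposition \ref{p:tensor}. We get homomorphisms $\rho^r_{ij}:\V^{\ten k}\to\U(\M)$ with $\rho^r_{ij}(a)\approx X(r,a)_{ij}$. We claim that for \emph{all} $x,y\in\V^{\ten k}$,
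\begin{equation}\label{e:all}
\gc{\rho^r_{ij}(x)}{\rho^{r'}_{pq}(y)}\approx1,\qquad
\rho^r_{ij}(x)\rho^{r'}_{ij}(x)\approx\rho^{r+r'}_{ij}(x),\qquad
\gc{\rho^r_{ij}(x)}{\rho^{r'}_{jq}(y)}\approx\rho^{rr'}_{iq}(xy),
\end{equation}
with indices as in the Steinberg relations and coefficients in $\mathcal{S}$.

For pure tensors this is Step 1. We extend the three relations in order, using Lemma \ref{l:extend}. Write either commutator relation as $\gc{\alpha(x)}{\beta(y)}\approx\gamma(xy)$, where $\gamma=1$ in the first. For pure $y$, compare the maps $x\mapsto\beta(y)\alpha(x)\beta(y)$ and $x\mapsto\alpha(x)\gamma(xy)$. Then, for arbitrary $x$, compare $y\mapsto\alpha(x)\beta(y)\alpha(x)$ and $y\mapsto\gamma(xy)\beta(y)$. For the second relation, compare its two sides directly. The maps used for the first relation are homomorphisms. Once it is proved, the maps used for the other two are multiplicative up to $O(\delta)$. This proves the claim.

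By \eqref{e:all}, for each subset $x$ the assignment $x_{ij}(r)\mapsto\rho_{ij}^r(x)$ is an $O(\delta)$-representation of $\Gamma$. For disjoint subsets these representations commute up to $O(\delta)$. For opposite pairs of indices, use $\rho^r_{ji}(y)\approx\gc{\rho^r_{jq}(y)}{\rho^1_{qi}(y)}$.

Let $F\subseteq\Gamma$ be a finite set containing $1$, the generators, and all terminal segments of the relators. For $g\in FF^{-1}$ fix a word representing $g$, empty for $g=1$ and of length one for a generator. Let $g[x]$ be its value in the representation attached to $x$. For $z\in(FF^{-1})^n$ put
$$\sigma(z)=\prod_{g\in FF^{-1}}g[\{I:z_I=g\}],$$
with the factors in a fixed order. Then
\begin{equation}\label{e:sigma}
\sigma(z)\sigma(z')\approx\sigma(zz')\qquad\text{whenever }z,z',zz'\in(FF^{-1})^n.
\end{equation}
Indeed, partition the $n$ points according to the value of $(z_I,z'_I)$. There are at most $|F|^4$ classes, and each $\rho^r_{ij}$ is multiplicative over disjoint unions. So \eqref{e:sigma} is one of finitely many fixed relations in a product of at most $|F|^4$ copies of $\Gamma$.

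\textbf{Step 3: averaging.} This step plays the role of parallel repetition; compare also the averaging over lamp configurations in \cite{Monod}. For $x,y\in F^n$ let
$$\kappa(x,y)=\tfrac12\big(\sigma(xy^{-1})+\sigma(yx^{-1})^*\big).$$
This contraction depends only on $xy^{-1}$. We have $\kappa(x,y)^*=\kappa(y,x)$, and $\kappa(x,y)\approx\sigma(x)\sigma(y)^*$ by \eqref{e:sigma}.

For fixed $x,z$ and uniformly random $y\in F^n$, put $\Theta=\kappa(x,y)\kappa(y,z)$. The $n$ random variables $\E[\Theta\,|\,y_I]-\E\,\Theta$ are projections of $\Theta$ onto mutually orthogonal subspaces. By Bessel's inequality there is a point $I$ with
\begin{equation}\label{e:bessel}
\E_{x,z}\,\E_{y_I}\big\lVert\E[\Theta\,|\,y_I]-\E\,\Theta\big\rVert_2^2\leq1/n.
\end{equation}
Write elements of $F^n$ as $(g,x)$, where $g$ is the coordinate at $I$ and $x\in F^{n-1}$. Put $\ell=|F|^{n-1}$, and give $\M\ten M_\ell$ the trace extending $\tau$ on each diagonal corner. For $g,h\in F$ define
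$$\Lambda(gh^{-1})=\ell^{-1}\big(\kappa((g,x),(h,y))\big)_{x,y\in F^{n-1}}\in\M\ten M_\ell.$$
This depends only on $gh^{-1}$, has operator norm and $2$-norm at most $1$, and has adjoint $\Lambda(hg^{-1})$. The entries of $\Lambda(gh^{-1})\Lambda(hg'^{-1})$ are the values of $\ell^{-1}\E[\Theta\,|\,y_I=h]$ at the pairs with $x_I=g$ and $z_I=g'$. By \eqref{e:bessel}, this product is independent of $h\in F$ up to $O(n^{-1/2})$. Comparing with $h=g$ and $h=g'$ gives
\begin{equation}\label{e:Lambda}
\Lambda(gh^{-1})\Lambda(hg'^{-1})=\Lambda(1)\Lambda(gg'^{-1})=\Lambda(gg'^{-1})\Lambda(1)\qquad\text{up to }O(n^{-1/2}).
\end{equation}

By \eqref{e:joint} and the Cauchy--Schwarz inequality, for $g\in FF^{-1}$,
$$\int_\R\norm{[1_{[t,\infty)}(\Lambda(1)),\Lambda(g)]}_2^2\,dt\leq\norm{[\Lambda(1),\Lambda(g)]}_2\,\norm{\Lambda(g)}_2=O(n^{-1/2}).$$
So for some $t\in[\frac13,\frac23]$, the projection $p'=1_{[t,\infty)}(\Lambda(1))$ commutes with every $\Lambda(g)$ up to $O(n^{-1/4})$. The same is true of $B=p'\Lambda(1)^{-1/2}$, which is $p'$ times a Lipschitz function of $\Lambda(1)$. Put $u(g)=B\Lambda(g)B$. Then $\norm{u(g)}\leq3$, $u(1)=p'$ and $u(g)^*=u(g^{-1})$. By \eqref{e:Lambda},
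$$\norm{u(gh^{-1})u(hg'^{-1})-u(gg'^{-1})}_2=O(n^{-1/4}),\qquad g,h,g'\in F.$$
For each generator $s$, it follows that $u(s)$ is within $O(n^{-1/4})$ of a unitary $\pi'(s)$ in the corner defined by $p'$. By the choice of $F$, these unitaries satisfy the relators of $\Gamma$ up to $O(n^{-1/4})$.

It remains to compare $\pi'$ with $\pi$. The column $W=\ell^{-1/2}(\sigma(1,x)w_I)_{x\in F^{n-1}}$ is an isometry. By \eqref{e:sigma} and \eqref{e:point}, $\sigma(s,x)\approx\sigma(1,x)w_I\pi(s)w_I^*$. Therefore
$$\Lambda(1)\approx WW^*,\qquad\Lambda(s)\approx W\pi(s)W^*.$$
Both $p'$ and $B$ have the form $f(\Lambda(1))$, where $f(0)=0$, $f(1)=1$ and $|f(\lambda)-f(\lambda')|=O(|\lambda-\lambda'|)$ for $\lambda'\in\{0,1\}$. Since $WW^*$ is a projection, \eqref{e:joint} gives $p'\approx B\approx WW^*$. Hence $u(s)\approx W\pi(s)W^*$.

As $p$ is finite and $\cN$ is properly infinite, $\M\ten M_\ell$ can be identified with a corner of $\cN$ whose first diagonal corner is $p\cN p$. Then $W$ is a partial isometry with finite initial projection $p$, so it extends to a unitary of $\cN$. After conjugating by its adjoint, $(p',\pi')$ is an $O(n^{-1/4})$-representation at distance $O(\delta+n^{-1/4})$ from $(p,\pi)$.

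Finally take $k=16(c+2)$, which is legitimate because $c$ is absolute. Let $d$ be the largest power of $2$ with $d^{c+2}\leq\ep^{-1/2}$. Then $\delta\leq\ep^{1/2}$ and $n^{-1/4}=d^{-4(c+2)}=O(\ep^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:stable}]
By a diagonal argument, it suffices to obtain the convergence for $g\in E_N(R_j)$, with $N\geq3$ and $j$ fixed. Put
$$\Gamma_0=\St_{2N+2}(R_{j+1}),\qquad\Gamma=\St_{4N+6}(R_{j+2}).$$
Lemma \ref{l:group}(1) gives homomorphisms $\iota_0:G\to\Gamma_0$ and $\iota:G\to\Gamma$. The composite $G\to\Gamma_0\to G$ is the identity on $E_N(R_j)$, and the composite $\Gamma_0\to G\to\Gamma$ is the natural map.

Let $\Gamma^+$ be as in Proposition \ref{p:reduce}. Choose finite presentations of $\Gamma_0,\Gamma,\Gamma^+$ with nested generating sets of elements $x_{pq}(r)$. Since $R$ contains $k$ commuting copies of $L$ which commute with $R_{j+2}$, the natural map $\Gamma\to G$ factors through $\Gamma^+$. We obtain a homomorphism $\Gamma^+\to G\to\Gamma$ fixing each generator of $\Gamma_0$. Describe it by words, using the one-letter word for each generator of $\Gamma_0$.

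Given an $\ep$-representation of $\Gamma^+$, apply Proposition \ref{p:reduce} and then substitute these words. The result is an $O(\ep^2)$-representation of the same group $\Gamma^+$. The projection and the generators of $\Gamma_0$ have moved by $O(\ep^{1/2})$.

If the initial projection has trace $1$ and $\ep$ is small, this can be iterated. The error is at least halved at each step, so the total displacement is $O(\ep^{1/2})$ and the traces stay in $[\frac12,2]$. The projections and the generators of $\Gamma_0$ therefore converge in $2$-norm. The relators of $\Gamma_0$ follow from those of $\Gamma^+$, so the limit is an exact representation of $\Gamma_0$.

Apply this to $\pi_n\ten e_{11}$, regarded as an $\ep_n$-representation of $\Gamma^+$ with $\ep_n\to0$. Composing the resulting representation with $\iota_0$ gives $\rho_n$.
\end{proof}

\subsection{Construction of the recovery channels}

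The boundary algebras need not be tracial. We pass to tracial algebras using the type $\mathrm{III}$ version of Connes' lemma, due to Marrakchi and de la Salle \cite[\S1]{MdlS}. Let $\vphi$ be a faithful normal state on $\A$. The core $(c(\A),\Tr)$ contains a projection $p$ with
\begin{equation}\label{e:core}
\Tr(pa)=\vphi(a),\qquad\norm{upu^*-p}_2^2\leq2\norm{u\vphi u^*-\vphi}^{1/2},\qquad a\in\A,\ u\in\U(\A).
\end{equation}
Here $p$ is the spectral projection of $\vphi^{1/2}\in L^2(\A)$ for $(1,\infty)$, and we have combined their estimate with the Powers--St\o rmer inequality. Thus $\M=p\,c(\A)p$ is tracial, and the channel $a\mapsto pap$ pulls its trace $\tau$ back to $\vphi$. The Petz dual of this channel \cite[Proposition 8.3]{OP} is a channel $\beta:\M\to\A$ satisfying
\begin{equation}\label{e:petz}
\la Ja\zeta,\beta(x)\zeta\ra=\tau(papx),\qquad a\in\A,\ x\in\M,
\end{equation}
where $\zeta$ is the GNS vector of $\vphi$ and $J$ its modular conjugation. In particular $\vphi\circ\beta=\tau$.

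\begin{proof}[Proof of Theorem \ref{t:example}]
Let $\B$ be the group von Neumann algebra of $G$, with canonical unitaries $\lambda_g$ and trace $\tau_G$. Since $G$ is countable, simple and non-amenable, $\B$ is a non-hyperfinite type $\mathrm{II}_1$ factor. Let $(V_n,\A_n)$ be a code over $\B$ satisfying the conditions of Theorem \ref{t:main}. As $\B$ acts standardly on $\cH$, it has a cyclic trace vector $\xi$.

Choose unitaries $u_n(g)\in\A_n$ with $u_n(g)\rec\lambda_g$, and consider the faithful normal states
$$\vphi_n=(1-\tfrac1n)\om_{V_n\xi}+\tfrac1n\om_{V_n\Om}$$
on $\A_n$. We have $\lambda_g\xi=u'\xi$ for a unitary $u'\in\B'$, and $u'$ is reconstructed by unitaries in $\A_n'$. Hence
\begin{equation}\label{e:central}
\norm{u_n(g)\vphi_nu_n(g)^*-\vphi_n}\to0.
\end{equation}
Let $p_n,\M_n,\tau_n,\beta_n,\zeta_n,J_n$ be associated with $\vphi_n$ as above. By \eqref{e:core} and \eqref{e:central}, there are unitaries $\pi_n(g)\in\M_n$ with $\norm{\pi_n(g)-p_nu_n(g)p_n}_2\to0$. They are asymptotically multiplicative, and $\tau_n(\pi_n(g))\to0$ for $g\neq1$.

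Let $\rho_n$ be given by Theorem \ref{t:stable}. By Lemma \ref{l:group}(2), $\Tr\circ\rho_n$ is the sum of a multiple of the regular trace and a constant, and the constant tends to $0$. That constant is the trace of the projection onto the $\rho_n$-invariant vectors. After removing this projection, $\rho_n$ extends to a normal $*$-homomorphism of $\B$, and $\Tr\circ\rho_n\leq2\tau_G$ for large $n$. Define channels $\theta_n:\B\to\M_n$ by
$$\theta_n(b)=\rho_n(b)_{11}+\tau_G(b)\big(p_n-\rho_n(1)_{11}\big).$$
Then $\norm{\theta_n(\lambda_g)-\pi_n(g)}_2\to0$, and $\tau_n\circ\theta_n\leq3\tau_G$ for large $n$.

Put $\mathcal{R}_n=\beta_n\circ\theta_n$. By \eqref{e:petz}, $\la J_nu_n(g)^*\zeta_n,\mathcal{R}_n(\lambda_g)\zeta_n\ra\to1$. By \eqref{e:central} and the Powers--St\o rmer inequality, $\norm{J_nu_n(g)^*\zeta_n-u_n(g)\zeta_n}\to0$. So $\norm{(\mathcal{R}_n(\lambda_g)-u_n(g))\zeta_n}\to0$. Since $\om_{V_n\xi}\leq2\vphi_n$ for $n\geq2$, we get
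\begin{equation}\label{e:vector}
\mathcal{R}_n(b)V_n\xi-V_nb\xi\to0
\end{equation}
for $b$ in the span of the $\lambda_g$. For large $n$ and all $b\in\B$,
$$\norm{\mathcal{R}_n(b)V_n\xi}^2\leq2\vphi_n(\mathcal{R}_n(b^*b))\leq6\norm{b\xi}^2,$$
so \eqref{e:vector} extends to all $b\in\B$.

Now let $b'\in\B'$ and choose $a_n'\in\A_n'$ with $a_n'\rec b'$. Applying $a_n'$ to \eqref{e:vector} gives $(\mathcal{R}_n(b)V_n-V_nb)b'\xi\to0$. As $\B'\xi$ is dense, $V_n^*\mathcal{R}_n(b)V_n\to b$ strongly. Finally $\B'\cong\B$, so the same construction gives recovery channels for the commutant.
\end{proof}

\section{Outlook}\label{s:outlook}

We close with three questions that these results do not answer.
\begin{itemize}
\item Automatic channel recovery holds for a class of algebras strictly larger than the hyperfinite ones, and the two classes have the same QWEP members. We have no intrinsic description of the larger class.
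\item Our example is of type $\mathrm{II}_1$. It would be interesting to find a full type $\mathrm{III}_1$ factor with the same property.
\item The proof of $(3)\Rightarrow(4)$ in Theorem \ref{t:main} uses compactness and gives no rate. A quantitative version would bound reconstruction errors at finite $N$ by the failure of cocycle intertwining at one time.
\end{itemize}

\begin{thebibliography}{99}
\small
\bibitem{AAS} G. Abrams, P. Ara and M. Siles Molina, \emph{Leavitt path algebras}, Lecture Notes in Math. 2191, Springer, 2017.
\bibitem{ALT} V. Alekseev, J. Liu and A. Thom, \emph{Spectral gap, internality of relative commutants, and non-hyperlinear groups}, arXiv:2609.37761.
\bibitem{ADH} A. Almheiri, X. Dong and D. Harlow, \emph{Bulk locality and quantum error correction in AdS/CFT}, JHEP 04 (2015) 163.
\bibitem{AHW} H. Ando, U. Haagerup and C. Winsl\o w, \emph{Ultraproducts, QWEP von Neumann algebras, and the Effros--Mar\'echal topology}, J. Reine Angew. Math. 715 (2016); arXiv:1306.0460.
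\bibitem{AKE} S. Atkinson and S. Kunnawalkam Elayavalli, \emph{On ultraproduct embeddings and amenability for tracial von Neumann algebras}, arXiv:1907.03359.
\bibitem{Bass} H. Bass, \emph{$K$-theory and stable algebra}, Publ. Math. IH\'ES 22 (1964).
\bibitem{BZ} J. Belk and M. C. B. Zaremsky, \emph{Twisted Brin--Thompson groups}, Geom. Topol. 26 (2022).
\bibitem{Bousso} R. Bousso, V. Chandrasekaran, P. Rath and A. Shahbazi-Moghaddam, \emph{Gravity dual of Connes cocycle flow}, Phys. Rev. D 102 (2020) 066008.
\bibitem{CFP} J. W. Cannon, W. J. Floyd and W. R. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. 42 (1996).
\bibitem{CVY} M. Chapman, T. Vidick and H. Yuen, \emph{Efficiently stable presentations from error-correcting codes}, arXiv:2311.04681.
\bibitem{Connes} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).
\bibitem{CK} J. Crann and M. J. Kang, \emph{Algebraic approach to spacetime bulk reconstruction}, arXiv:2412.00298.
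\bibitem{CKLT} J. Crann, D. W. Kribs, R. H. Levene and I. G. Todorov, \emph{Private algebras in quantum information and infinite-dimensional complementarity}, J. Math. Phys. 57 (2016).
\bibitem{FL} T. Faulkner and M. Li, \emph{Asymptotically isometric codes for holography}, arXiv:2211.12439.
\bibitem{GJNS} W. Gangbo, D. Jekel, K. Nam and D. Shlyakhtenko, \emph{Duality for optimal couplings in free probability}, arXiv:2105.12351.
\bibitem{HW1} U. Haagerup and C. Winsl\o w, \emph{The Effros--Mar\'echal topology in the space of von Neumann algebras}, Amer. J. Math. 120 (1998).
\bibitem{HW2} U. Haagerup and C. Winsl\o w, \emph{The Effros--Mar\'echal topology in the space of von Neumann algebras II}, J. Funct. Anal. 171 (2000).
\bibitem{Harlow} D. Harlow, \emph{The Ryu--Takayanagi formula from quantum error correction}, Comm. Math. Phys. 354 (2017).
\bibitem{MIP} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, $\mathrm{MIP}^*=\mathrm{RE}$, arXiv:2001.04383.
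\bibitem{Tensor} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, \emph{Quantum soundness of testing tensor codes}, arXiv:2111.08131.
\bibitem{KK} M. J. Kang and D. K. Kolchmeyer, \emph{Holographic relative entropy in infinite-dimensional Hilbert spaces}, Comm. Math. Phys. 400 (2023).
\bibitem{KM} S. Krsti\'c and J. McCool, \emph{Presenting $GL_n(k\la T\ra)$}, J. Pure Appl. Algebra 141 (1999).
\bibitem{LIN} $\mathrm{LIN}\text{-}\mathrm{MIP}^*=\mathrm{RE}$, preprint, arXiv:2612.47621.
\bibitem{MdlS} A. Marrakchi and M. de la Salle, \emph{Almost synchronous correlations and Tomita--Takesaki theory}, arXiv:2307.08129.
\bibitem{Monod} N. Monod, \emph{Lamplighters and the bounded cohomology of Thompson's group}, Geom. Funct. Anal. 32 (2022).
\bibitem{Mont} S. Montgomery, \emph{Fixed rings of finite automorphism groups of associative rings}, Lecture Notes in Math. 818, Springer, 1980.
\bibitem{NV} A. Natarajan and T. Vidick, \emph{A quantum linearity test for robustly verifying entanglement}, Proc. STOC 2017.
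\bibitem{OP} M. Ohya and D. Petz, \emph{Quantum entropy and its use}, Springer, 1993.
\bibitem{Peterson} J. Peterson, \emph{On ultraproduct approximations and property (T) factors}, arXiv:2605.16669.
\bibitem{dlS} M. de la Salle, \emph{Orthogonalization of positive operator valued measures}, C. R. Math. 360 (2022); arXiv:2103.14126.
\bibitem{T2} M. Takesaki, \emph{Theory of operator algebras II}, Springer, 2003.
\end{thebibliography}

\end{document}
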